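\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\qed{\hfill\rule{.2cm}{.2cm}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\1{{\mathbf 1}}
\def\o{\omega}
\def\nn{{\mathfrak n}}
\def\dd{{\mathfrak d}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rmk}[theo]{Remark}

\title{A quenched invariance principle for random walks on percolation clusters with one-way edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish a quenched invariance principle for the non-reversible random walk on a supercritical percolation cluster of $\Z^d$, $d\geq 3$, in which a small positive fraction of the edges can be crossed in one direction only. The result holds for every $p>p_c$. It also covers isotropic directed percolation with density close to one.
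\end{abstract}

\section{Introduction}

Consider the random resistor-diode network in $\Z^d$, see \cite{BrH,Re}. Independently of each other, the edges of the grid are {\it two-way} with probability $p$, {\it one-way} in either direction with probability $q$ for each direction, and closed with probability $1-p-2q$. We set $a(x,y)=1$ if the edge between $x$ and $y$ can be crossed from $x$ to $y$, and $a(x,y)=0$ otherwise. A {\it directed path} is a path all of whose steps satisfy $a=1$. The case $q=0$ is Bernoulli bond percolation, whose critical probability is denoted by $p_c$. The case $p=r^2$, $q=r(1-r)$ is directed percolation, where each oriented edge is independently open with probability $r$; see \cite{LRS} for the structure of its infinite components.

The walker may also have random preferences. Let $\BB$ be the set of unit vectors of $\Z^d$, and let $v_x=(v_x(b),b\in\BB)$, $x\in\Z^d$, be i.i.d.\ vectors of positive {\it weights}, independent of $a$. We assume that their law is invariant under the isometries of $\Z^d$ that fix the origin. The reader may keep in mind the case $v\equiv1$. Let $Q$ be the law of $\o=(a,v)$.

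Let $\CC=\CC(\o)$ be the set of points from which an infinite self-avoiding directed path starts. A walker who steps out of $\CC$ is confined for ever to a finite set, so we suppress these steps. For $x\in\CC$, let $P^\o_x$ be the law of the Markov chain $(X(t),t\in\R_+)$ on $\CC$ with $X(0)=x$ and generator
\[
\LL^\o f(x)=\frac1{n^\o(x)}\sum_{y\sim x,\ y\in\CC}a(x,y)\,v_x(y-x)\,(f(y)-f(x))\,,
\]
where $n^\o(x)$ normalizes the total jump rate to $1$.

When $q=0$, $v\equiv1$ and $p>p_c$, this is the simple random walk on the infinite cluster. Its quenched invariance principle is due to Sidoravicius and Sznitman \cite{SS} for $d\geq4$, and to Mathieu and Piatnitski \cite{MP} and Berger and Biskup \cite{BB} for $d\geq2$. These proofs rest on reversibility, which provides an invariant measure for the environment seen from the walker, a corrector, and Barlow's Gaussian bounds \cite{Ba}. None of these tools is available when $q>0$.

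Non-reversible walks with zero speed have mostly been studied under an exact structural assumption, as for balanced \cite{BD} or doubly stochastic \cite{KT} environments, or else near the simple random walk on the full grid. In the latter setting, the invariance principle for isotropic environments in $d\geq3$ is a theorem of Bricmont and Kupiainen \cite{BK}; see also \cite{SZ,BZ,Bau}. In these perturbative works every step has positive probability. Walks on i.i.d.\ directed graphs are considered in \cite{HS}, with emphasis on directional transience and speed. The walk defined above is neither reversible nor elliptic, and for $p<1$ it is not close to the simple random walk on $\Z^d$.

Fix $p_*\in\,]p_c,1]$. We call $Q$ {\it $\kappa$-admissible} if $|p-p_*|\leq\kappa$, $q\leq\kappa$ and $|\log v_x(b)|\leq\kappa$ almost surely. Let $Q_*$ be the law with $p=p_*$, $q=0$ and $v\equiv1$.

\begin{theo}\label{theo}
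Let $d\geq3$ and $p_*\in\,]p_c,1]$. There exists $\kappa>0$ such that the following holds for every $\kappa$-admissible law $Q$. For $Q$ almost every $\o$ with $0\in\CC(\o)$, the law under $P^\o_0$ of $(\eps X(t/\eps^2),t\in\R_+)$ converges, as $\eps\to0$, to that of a Brownian motion with deterministic covariance $\sigma^2(Q)Id$, where $0<\sigma^2(Q)<\infty$. Moreover $\sigma^2(Q)\to\sigma^2(Q_*)$ as $\kappa\to0$, uniformly over $\kappa$-admissible laws.
\end{theo}

Thus, in $d\geq 3$, the theorem of \cite{MP,BB} survives the loss of reversibility at every supercritical density. Taking $p_*=1$, we obtain the invariance principle for directed percolation with $r$ close to $1$. The special case $p=1$, $q=0$ gives a short proof of the theorem of \cite{BK} for uniformly small perturbations. The result is perturbative in $q$ and in the weights: we prove nothing about large $q$, nor about $d=2$.

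The proof uses neither a corrector nor a perturbation series. Its core is a loop between two statements. If harmonic functions are almost Lipschitz and small balls are hard to hit, then a single edge has little influence on the exit law from a large ball. By a concentration inequality, that law is then nearly centered and isotropic (Section \ref{ss:conc}). Conversely, such exit laws make the trajectory nearly Brownian on a larger scale, even in the presence of many uncontrolled regions, and this restores the regularity (Section \ref{ss:reg}). The loop ignores time. One-way edges create traps whose depth has a polynomial tail, see Remark \ref{rk:trap}, and a separate argument, based on the level sets of the Green function, shows that the exponent of this tail is large (Section \ref{ss:trap}).

Several ideas are borrowed. Working with exit laws from balls of random radius comes from Bolthausen and Zeitouni \cite{BZ}. Traps are controlled across scales, by other means, in \cite{BK,SZ}. Sensitivity estimates and large scale regularity are basic tools of quantitative homogenization, see \cite{GO,AS} and, for percolation, \cite{AD}. An oscillation inequality for non-elliptic balanced walks is deduced from Brownian approximation in \cite{BCDG}.

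{\it Note on the constants:} $c$ and $C$ are positive constants that depend only on $d$ and $p_*$ and may change from line to line. The same applies to the thresholds implicit in the word `large'. We decrease $\kappa$ finitely many times, and all estimates are uniform over $\kappa$-admissible laws.

\section{Proof of the theorem}

Let $|x|$ be the Euclidean norm and $B(z,r)=\{x\in\Z^d;\,|x-z|<r\}$. Let $\tau(z,r)$ be the exit time from $B(z,r)$ and $H(z,r)$ the entrance time into it. By the definition of $\CC$, the walk leaves every finite set. A function $u$ on $\CC$ is {\it harmonic in $B$} if $\LL^\o u=0$ on $\CC\cap B$. We write $\osc(u;z,r)$ for the oscillation of $u$ on $\CC\cap B(z,r+1)$, with value $0$ if this set is empty. Expectations under $Q$ are denoted by $Q[\,\cdot\,]$.

\subsection{Geometry of the cluster}\label{ss:geo}

{\bf Good sites}: given an integer $N$, attach to each site $i\in\Z^d$ the {\it cell} $\Lambda_i=Ni+[0,N[^d$. The site $i$ is {\it good} if the box $Ni+[-5N,5N]^d$ contains no one-way edge, its two-way edges form exactly one cluster $K_i$ of $\ell^\infty$ diameter at least $N$, and $K_i$ meets $\Lambda_i$. It is classical, see \cite{PP} and \cite[Chapter 7]{G}, that
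\begin{equation}\label{eq:good}
Q_*[\,i\hbox{ is not good}\,]\leq Ce^{-cN}\,,
\end{equation}
and that, at any fixed supercritical density, a ball of radius $r$ misses the infinite cluster with probability exponentially small in $r$.

Two sites are $*$-adjacent if their $\ell^\infty$ distance is $1$. If $i$ and $j$ are good and $*$-adjacent, then $K_i\cap K_j\neq\emptyset$. If $i$ is good, any point of $\Lambda_i$ that lies on a directed path of $\ell^\infty$ diameter at least $N$ belongs to $K_i$. In particular, if $\Lambda_i$ meets $\CC$ then $K_i\subset\CC$.

We use the following fact, see \cite{DP,Ti}. If $D\subset\Z^d$ is finite and $*$-connected and $I$ is a connected component of its complement, then the sites of $I$ having a neighbor in $D$ form a $*$-connected set. We call these sets the {\it parts} of the boundary $\partial D$. The part lying in the infinite component is denoted by $\partial_\infty D$.

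\medskip
{\bf Localization}: an event is {\it carried by} a ball $B$ if it is determined by $\CC\cap B$ and the restriction of $\o$ to $B$, and if it holds whenever $\CC\cap B=\emptyset$.

\begin{lm}\label{lm:loc}
(a) Each of the events $\{\CC\cap B(z,r)=\emptyset\}$ and $\{z\notin\CC$ and a directed path from $z$ leaves $B(z,r)\}$ has probability at most $Ce^{-cr}$.

(b) If $E$ is carried by $B(z,r)$, there is an event $E^\circ\subset E$, depending only on the restriction of $\o$ to $B(z,3r)$, such that $Q[E\setminus E^\circ]\leq Ce^{-cr}$. It does not depend on $Q$, and it involves the weights only if $E$ does.
\end{lm}

{\it Proof}: we may assume $r$ large. The first bound in (a) follows by monotonicity in $p$, since $\CC$ contains the infinite cluster of two-way edges. Fix $N$ large, and then $\kappa$ small, so that sites are good with probability close to $1$. Start from the sites whose cell meets $B(z,r)$, add the $*$-clusters of non-good sites that meet them or are $*$-adjacent to them, and call the result $D$. Let $U=\{ND\subset B(z,3r/2)\}$. This event depends on the edges of $B(z,2r)$, and $Q[U^c]\leq Ce^{-cr}$ by a Peierls argument.

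On $U$, the sets $K_i$, $i\in\partial_\infty D$, lie in a single two-way cluster, which is met by every directed path from $B(z,r)$ to the complement of $B(z,2r)$. So, on $U$, the set $\CC\cap B(z,r)$ is either empty or equal to the set $\CC^\circ$ of starting points of such paths. This gives the second bound in (a). For (b), let $E^\circ$ be the event that $U$ holds and that the condition defining $E$ holds with $\CC^\circ$ in place of $\CC\cap B(z,r)$. \qed

\begin{rmk}\label{rk:cont}
In a fixed ball $B$ there are finitely many possibilities for $\CC\cap B$ and the edges. For each of them, exit distributions are continuous functions of the weights, and their supports do not depend on the weights. Also, the $Q$ probability of an event depending on finitely many edges tends to its $Q_*$ probability as $\kappa\to0$. With Lemma \ref{lm:loc}, this transfers estimates at a fixed scale from $Q_*$ to $Q$.
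\end{rmk}

\subsection{Regular balls}

Set $h=d-2-\frac1{10}$. Let $\theta\leq\frac1{20}$ be the inverse of an integer. It is chosen small in terms of $d$ and $p_*$, as required in the proofs of Lemmas \ref{lm:rev} and \ref{lm:reg}. For $\alpha\in\,]0,1[$, we say that $(z,r)$ is {\it $\alpha$-regular} if
\begin{align}
&\osc(u;z,\theta r)\leq\theta^\alpha\osc(u;z,r)&&\hbox{for all $u$ harmonic in }B(z,r)\,,\label{R1}\\
&P^\o_x[H(z,\theta r)<\tau(z,r/\theta)]\leq\theta^h/2&&\hbox{for all $x\in\CC$ with }|x-z|\geq r-1\,.\label{R2}
\end{align}
{\it Regular} means $\frac9{10}$-regular. {\it Strongly regular} means regular with both right-hand sides divided by $2$. These events are carried by $B(z,r/\theta+1)$. Note that (\ref{R1}) is a bound on the total variation distance between exit laws from $B(z,r)$.

\begin{lm}\label{lm:hit}
Let $\rho\geq2$ and $\rho_j=\rho\theta^{-j}$. If (\ref{R2}) holds at $(z,\rho_j)$ for $1\leq j\leq J$, then, for $j\leq J$ and $x\in\CC$ with $|x-z|\geq\rho_j$,
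\[
P^\o_x[H(z,\rho)<\tau(z,\rho_{J+1})]\leq\theta^{jh}\,.
\]
\end{lm}

{\it Proof}: let $b_j$ be the supremum of $P^\o_x[H(z,\rho_{j-1})<\tau(z,\rho_{J+1})]$ over $|x-z|\geq\rho_j-1$. Then $b_J\leq\theta^h/2$ and, by the Markov property, $b_j\leq\theta^h/2+b_{j+1}b_j$. Since $\theta^h\leq\frac12$, backward induction gives $b_j\leq\theta^h$. The probability in the statement is at most $b_j\cdots b_1$. \qed

\medskip
{\bf The reversible case}: we recall Theorem 1.2(a) of Barlow and Hambly \cite{BH}, which is classical when $p_*=1$. Under $Q_*$, for $d\geq3$, there are random variables $S_y$ with $Q_*[y\in\CC,S_y\geq n]\leq C\exp(-n^c)$ such that the Green function $g$ of the walk satisfies
\begin{equation}\label{eq:BH}
c|x-y|^{2-d}\leq g(x,y)\leq C|x-y|^{2-d}\qquad\hbox{for }x,y\in\CC,\ |x-y|\geq S_y\,.
\end{equation}

\begin{lm}\label{lm:rev}
There are constants $A$, $C_H$ and $\beta\in\,]0,\frac14]$ such that each of the following has $Q_*$ probability at least $1-C\exp(-r^c)$.

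(a) Every $u\geq0$ harmonic in $B(z,Ar)$ satisfies $\max u\leq C_H\min u$ on $\CC\cap B(z,r)$.

(b) $(z,r)$ is $\beta$-regular.
\end{lm}

{\it Proof}: (a) is a form of Barlow's Harnack inequality; we recall the balayage argument. Assume that $S_y\leq r$ on $\CC\cap B(z,3r)$. Write $H=H(z,3r)$ and $\tau=\tau(z,Ar)$, and let $g'$ be the Green function killed at $\tau$. The function $E^\o_x[u(X(H));H<\tau]$ equals $u$ in $B(z,3r)$. It has the form $\sum_yg'(x,y)\mu(y)$ with $\mu\geq0$ supported by $3r-1\leq|y-z|<3r$. For such $y$ and for $x\in\CC\cap B(z,r)$, (\ref{eq:BH}) shows that $g'(x,y)=g(x,y)-E^\o_x[g(X(\tau),y)]$ is of order $r^{2-d}$, provided $A$ is large. This proves (a).

If $\theta\leq1/(2A)$, then (a) at radius $r/A$ gives (\ref{R1}) with the factor $1-1/C_H$, which is at most $\theta^\beta$ for a suitable $\beta$. Next, with the required probability there is $y\in\CC\cap B(z,\theta r)$ with $S_y\leq\theta r$. Stopping the supermartingale $g(X(t),y)$ at $H(z,3\theta r)$ bounds the left-hand side of (\ref{R2}) by $C\theta^{d-2}$, with $C$ independent of $\theta$. This is at most $\theta^h/2$ for small $\theta$. \qed

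\subsection{From regularity to concentration}\label{ss:conc}

Let $\FF$ be the finite family of polynomials $\xi_i$, $\xi_i\xi_j$ and $\xi_i^2-\xi_j^2$, $i\neq j$. Given an integer $L$, we write $\langle\cdot\rangle$ for the average over a radius $R$ uniformly distributed in $[L,2L]$. A point $x$ is {\it $(L,\gamma)$-balanced} if $x\notin\CC$ or
\[
\Big|\Big\langle E^\o_x\Big[f\Big(\frac{X(\tau(x,R))-x}L\Big)\Big]\Big\rangle\Big|\leq L^{-\gamma}\qquad\hbox{for all }f\in\FF\,.
\]
This event is carried by $B(x,2L+1)$. For $x\in\CC$, put $t_L(x)=L^{-2}\langle E^\o_x[\tau(x,R)]\rangle$, and let $G(x)$ be the expected total time spent at $x$ under $P^\o_x$. We fix
\[
\eta=\frac1{100d}\,,\qquad M=48d\,,\qquad K=\frac{2dM}\eta\,,
\]
and consider the two estimates
\begin{align}
Q[(0,r)\hbox{ is not regular}]&\leq r^{-K}\,,\label{eq:I}\\
Q[0\in\CC,\ G(0)>t]&\leq Ct^{-K}\quad\hbox{for all }t\geq1\,.\label{eq:G}
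\end{align}

\begin{lm}\label{lm:conc}
Let $L$ be large.

(a) If (\ref{eq:I}) holds for all integers $r\in[L^\eta,10L]$, then $Q[0$ is not $(L,\frac1{12})$-balanced$]\leq L^{-3d}$.

(b) $Q_*[0$ is not $(L,\frac\beta4)$-balanced$]\leq L^{-3d}$.

(c) Under the assumption of (a) and (\ref{eq:G}), there is a number $m_L\geq0$ such that
\[
Q[0\in\CC,\ |t_L(0)-m_L|>L^{-1/12}]\leq L^{-3d}\,.
\]
\end{lm}

{\it Proof}: in cases (a) and (c), take $\alpha=\frac9{10}$ and $\rho=\lceil L^\eta\rceil$. In case (b), take $\alpha=\beta$ and $\rho=\lceil L^{\beta\eta}\rceil$. Set $\rho_j=\rho\theta^{-j}$. Let $\Omega_L$ be the event that
\begin{itemize}
\item $(z,r)$ is $\alpha$-regular for all $z\in B(0,3L)$ and all integers $r\in[\rho,10L]$;
\item $\CC$ meets $B(0,\rho)$, and no directed path from a point $x\in B(0,3L)\setminus\CC$ leaves $B(x,\rho/4)$;
\item in case (c) only, $G\leq\rho$ on $\CC\cap B(0,2L)$.
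\end{itemize}
By the assumptions and Lemmas \ref{lm:loc} and \ref{lm:rev}, $Q[\Omega_L^c]\leq CL^{d+1-2dM}$ in all three cases.

We start with (a) and (b). Fix $f\in\FF$ and let $u_R(x)=E^\o_x[f(X(\tau(0,R))/L)]$, with $u_R=f(\cdot/L)$ everywhere outside $B(0,R)$. Let $F(\o)$ be the mean value of $\langle u_R\rangle$ on $\CC\cap B(0,\rho)$, or $0$ if this set is empty. Then $|F|\leq C$. Some isometry of the grid changes $f$ into $-f$, hence $Q[F]=0$.

\medskip
{\bf Step 1}: we bound the influence of one coordinate. For $y\in B(0,3L)$ put
\[
O_y=\big\langle\osc(u_R;y,\rho_1)\,\1_{|y|+\rho_2\leq R}\big\rangle\,.
\]
On $\Omega_L$, iterating (\ref{R1}) bounds the quantity inside the brackets by $C(\rho/|R-|y||)^\alpha$. Since $\alpha<1$,
\begin{equation}\label{eq:O}
O_y\leq C(\rho/L)^\alpha\,.
\end{equation}
Let $\o,\o'\in\Omega_L$ differ only in the weight $v_y$, or only in one edge containing $y$. Primes refer to $\o'$. We claim that
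\begin{equation}\label{eq:infl}
|F-F'|\leq C\Big(\frac\rho{\rho+|y|}\Big)^h\Big(O_y+\frac\rho L+O'_y\,\1_{|y|<3\rho}\Big)\,.
\end{equation}

A point belonging to exactly one of $\CC$ and $\CC'$ has, in both environments, a directed path to an endpoint of the modified edge. By the definition of $\Omega_L$, the two clusters therefore agree in $B(0,3L)\setminus B(y,\rho/3)$, and the two generators agree in $B(0,2L)\setminus B(y,\rho/2)$.

Run the walk in $\o'$ from a point $x\in\CC\cap B(0,R)\setminus B(y,\rho)$ until $\tau(0,R)$. Call {\it excursion} a piece of trajectory that begins on entering $B(y,\rho)$ and ends on leaving $B(y,\rho_1)\cap B(0,R)$. Outside the excursions the walk follows the dynamics of $\o$, so that $u_R(X(t))$ evolves as a martingale. Hence $u'_R(x)-u_R(x)$ is the expected sum of the increments of $u_R$ over the excursions. By Lemma \ref{lm:hit}, applied in $\o$, a first excursion occurs with probability at most $C(\rho/|x-y|)^h$, and each further one with conditional probability at most $\frac12$. If $R\geq|y|+\rho_2$, each increment is at most $\osc(u_R;y,\rho_1)$ in absolute value. If $|R-|y||<\rho_2$, it is at most $C$. For smaller $R$ there is no excursion. Thus
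\[
\langle|u_R(x)-u'_R(x)|\rangle\leq C(\rho/|x-y|)^h\,(O_y+\rho/L)\,.
\]
When $|y|\geq3\rho$, averaging over $x\in\CC\cap B(0,\rho)$ gives (\ref{eq:infl}). When $|y|<3\rho$, use one point $x\in\CC$ with $5\rho\leq|x|<5\rho+1$, and note that $|F-\langle u_R(x)\rangle|\leq O_y$ and $|F'-\langle u'_R(x)\rangle|\leq O'_y$.

\medskip
{\bf Step 2}: we use the moment version of the Efron-Stein inequality, \cite[Theorem 2]{BBLM}. If $F^e$ is obtained from $F$ by resampling the coordinate $e$, here an edge or a weight vector, then
\[
\|F-Q[F]\|_M^2\leq C_M\Big\|\sum_e(F-F^e)^2\Big\|_{M/2}\,.
\]
(It extends to countably many coordinates by martingale convergence.) A coordinate at distance $s\geq3L$ from the origin changes $F$ with probability at most $Ce^{-cs}$, by Lemma \ref{lm:loc}(a). For the other coordinates, the terms where one of the two environments is outside $\Omega_L$ contribute at most $CL^d\|F\|_\infty^2Q[\Omega_L^c]^{2/M}$. So, as long as $\|F\|_\infty\leq L$,
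\begin{equation}\label{eq:ES}
\|F-Q[F]\|_M^2\leq CW+C/L\,,
\end{equation}
where $W$ is any deterministic bound for the sum over $y\in B(0,3L)$ of the squared right-hand side of (\ref{eq:infl}). Since $d\geq3$, we have $d-2h\leq\frac65$, and therefore
\begin{equation}\label{eq:sum}
\sum_{y\in B(0,3L)}\Big(\frac\rho{\rho+|y|}\Big)^{2h}\leq C\rho^{2d}L^{6/5}\,.
\end{equation}
In case (a), (\ref{eq:O}) and (\ref{eq:sum}) give $W\leq C\rho^{2d+2}L^{-3/5}\leq CL^{-1/3}$. By Markov's inequality, $|F|\leq\frac12L^{-1/12}$ outside an event of probability $CL^{-M/12}=CL^{-4d}$. Since $|F-\langle u_R(0)\rangle|\leq O_0$ when $0\in\CC$, (a) follows.

\medskip
{\bf Step 3}: in case (b) the exponent $\beta$ may be too small for this computation, and we use reversibility instead. Let $\EE_R(s)$ be the sum of $(u_R(x)-u_R(x'))^2$ over the edges of $\CC$ that meet $B(0,s\wedge R)$. On $\Omega_L$,
\[
\EE_R(s)\leq Cs^{d-2}(s/L)^{2\beta}\qquad\hbox{for }s\geq\rho\,.
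\]
For $s\geq L/4$ this is the Dirichlet principle, with competitor $f(\cdot/L)$. For $s<L/4$ it follows from the Caccioppoli inequality $\EE_R(s)\leq Cs^{d-2}\osc(u_R;0,3s)^2$ and (\ref{R1}).

By (\ref{R1}) at $(y,\rho_2)$, the exit laws from $B(y,\rho_2)$ of two points of $\CC\cap B(y,\rho_1+1)$ are not mutually singular. These points are thus joined by a path of open edges that meet $B(y,\rho_2)$. So $\osc(u_R;y,\rho_1)^2$ is at most $C\rho^d$ times the energy of these edges. Grouping the points $y$ in dyadic shells, we get
\[
\sum_y\Big(\frac\rho{\rho+|y|}\Big)^{2h}O_y^2\leq C\rho^{4d}\sum_{s=2^k}s^{d-2-2h}(s/L)^{2\beta}\leq C\rho^{4d}L^{-2\beta}\,,
\]
because $d-2-2h\leq-\frac45$ and $\beta\leq\frac14$. The other terms of (\ref{eq:infl}) are bounded by (\ref{eq:O}) and (\ref{eq:sum}). Hence $W\leq CL^{-\beta}$. In this case $Q_*[\Omega_L^c]$ decays faster than any power of $L$, so (\ref{eq:ES}) holds for moments of any order, and (b) follows as above.

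\medskip
{\bf Step 4}: for (c), take $u_R(x)=L^{-2}E^\o_x[\tau(0,R)]$. Define $F$ as before, but truncated at $L$, and put $m_L=Q[F]$. On $\Omega_L$, if $r\geq\rho$ and $B(z,r)\subset B(0,2L)$, Lemma \ref{lm:hit} gives
\[
E^\o_x[\tau(z,r)]\leq C\sum_{y\in\CC\cap B(z,r)}\Big(\frac\rho{\rho+|x-y|}\Big)^hG(y)\leq C\rho^dr^{21/10}\,.
\]
In particular $u_R\leq\Gamma:=C\rho^dL^{1/10}$, and the truncation has no effect on $\Omega_L$. In a ball $B(y,r)\subset B(0,R)$, the function $u_R$ is the sum of a harmonic function and of $L^{-2}E^\o_x[\tau(y,r)]$. So
\[
\osc(u_R;y,\theta r)\leq\theta^\alpha\osc(u_R;y,r)+C\Gamma\,(r/L)^{21/10}\,.
\]
Iterating, we obtain (\ref{eq:O}) with an extra factor $\Gamma$. In Step 1 the martingale is now $u_R(X(t))+t/L^2$, and the mean duration of an excursion is at most $C\rho^{d+1}$ since $\o'\in\Omega_L$. So (\ref{eq:infl}) holds with $\Gamma\rho/L$ in place of $\rho/L$. Thus $W\leq C\rho^{4d+2}L^{-2/5}\leq CL^{-1/3}$, and we conclude as in Step 2. \qed

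\subsection{From concentration to regularity}\label{ss:reg}

We say that $(z,r)$ is {\it passable} if, from every $x\in\CC\cap B(z,r/8)$, the walk reaches $\{y;\,y_1\geq z_1+r/4\}$ before $\tau(z,r)$ with probability at least $c_0$. The constant $c_0=c_0(d)>0$ is fixed in the next proof. This event is carried by $B(z,r+1)$.

\begin{lm}\label{lm:reg}
Let $\gamma\in\{\frac1{12},\frac\beta4\}$, let $L$ be large, and put $\ell=\lfloor L^{1-\gamma/(4d)}\rfloor$. Assume that
\[
Q[0\hbox{ is not $(\ell,\gamma)$-balanced}]\leq\ell^{-3d}\,,
\]
and that $Q[(0,r)$ is not $\beta$-regular$]\leq r^{-K}$ for all integers $r\in[\sqrt L,L/2]$. Then $(0,L)$ is strongly regular with probability at least $1-L^{-K}/4$. With probability at least $1-\exp(-L^c)$, it is passable and satisfies (\ref{R2}).
\end{lm}

{\it Proof}: put $\lambda=L/\ell$ and $m=\lfloor\lambda^{1/20}\rfloor$. Note that $\ell^{-\gamma}\leq\lambda^{-2}$. Let $E$ be the event that the unbalanced points of $B(0,2L/\theta)$ can be covered by $m$ balls of radius $20\ell$. If $E$ fails, there are $m$ such points at mutual distances at least $20\ell$. The corresponding local events given by Lemma \ref{lm:loc}(b) are independent, so
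\[
Q[E^c]\leq\big(CL^d(\ell^{-3d}+e^{-c\ell})\big)^m\leq2^{-m}\leq\exp(-L^c)\,.
\]
From now on we work on $E$, and call $L\zeta_1,\dots,L\zeta_m$ the centers of the covering balls.

\medskip
{\bf Step 1}: we compare the walk with Brownian motion. Define a chain $(Y_n)$, with $Y_0=x\in\CC$, by observing the walk at successive stopping times. From $Y_n=y$, run the walk until $\tau(y,R)$, where $R$ is a fresh random radius. It is uniform in $[\ell,2\ell]$ if $y$ is balanced, and uniform in $[L\lambda^{-1/8},2L\lambda^{-1/8}]$ if not. Given $D\subset\{\xi\in\R^d;\,|\xi|<2/\theta\}$, let $\nn$ be the first $n$ with $Y_n/L\notin D$; it is almost surely finite. We claim that, if $f\in C^3(\R^d)$ and its derivatives up to order $3$ are bounded by $1$, and if $\Delta f\leq0$ in $D$, then
\begin{equation}\label{eq:comp}
E^\o_x[f(Y_\nn/L)]\leq f(x/L)+C\lambda^{-1/20}\,.
\end{equation}

The function $\psi(\xi)=(1+|\xi|^2)^{-1/2}$ is superharmonic because $d\geq3$. Put
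\[
\Psi(\xi)=\sum_{j\leq m}\psi\big(\lambda^{1/4}(\xi-\zeta_j)\big)\,,\qquad
\Phi(\xi)=f(\xi)-\lambda^{-1/8}|\xi|^2+C_1\lambda^{-1/8}\Psi(\xi)\,.
\]
Since $0\leq\Psi\leq m$, it suffices to show that $\Phi(Y_n/L)$ is a supermartingale up to time $\nn$, for a suitable $C_1$.

At an unbalanced point $y$ we have $\Psi(y/L)\geq\frac12$. The next position is at distance at least $\big|R-|y-L\zeta_j|\big|-1$ from $L\zeta_j$, whatever the environment. Integrating in $R$, the expected next value of $\Psi$ is at most $Cm\lambda^{-1/8}\log\lambda\leq\frac14$. The first two terms of $\Phi$ change by at most $C\lambda^{-1/8}$. So $\Phi$ decreases in mean if $C_1$ is large.

At a balanced point, the increment of $Y/L$ has norm between $1/\lambda$ and $3/\lambda$. Its mean is $O(\lambda^{-3})$, and its matrix of second moments is scalar up to $O(\lambda^{-4})$. In the region considered, the derivatives of $\Phi$ up to order $3$ are $O(\lambda^{3/4})$, and $\Delta\Phi\leq-2d\lambda^{-1/8}$ in $D$. By Taylor's formula, the mean increment of $\Phi$ is at most $-\lambda^{-17/8}+C\lambda^{-9/4}<0$. This proves (\ref{eq:comp}).

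\medskip
{\bf Step 2}: take $D=\{2\theta<|\xi|<1/\theta\}$, and for $f$ a constant multiple of a smooth, compactly supported, nonnegative function equal to $|\xi|^{2-d}$ for $\theta\leq|\xi|\leq2/\theta$. Between two observations the walk moves by $o(L)$. So, if $H(0,\theta L)<\tau(0,L/\theta)$, then $\theta\leq|Y_\nn|/L\leq2\theta$. By (\ref{eq:comp}), for $|x|\geq L-1$ this has probability at most $2(2\theta)^{d-2}$, which is at most $\theta^h/4$ for small $\theta$. This is the strong form of (\ref{R2}).

Now take $D=\{|\xi|<\frac12\}$. The walk then stays in $B(0,L)$ until the chain stops. For a smooth function $\varphi$ on the unit sphere, let $\bar\varphi$ be its harmonic extension to the unit ball. Applying (\ref{eq:comp}) to smooth extensions of $\pm\bar\varphi(2\,\cdot)$, we get, for $x\in\CC\cap B(0,L/2)$,
\begin{equation}\label{eq:exit}
\big|E^\o_x[\varphi(Y_\nn/|Y_\nn|)]-\bar\varphi(2x/L)\big|\leq C(\varphi)\,\lambda^{-1/20}\,.
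\end{equation}
Fix a nonzero $\varphi$ with values in $[0,1]$ and support in $\{\xi_1>\frac12\}$. Then (\ref{eq:exit}) shows that $(0,L)$ is passable with $c_0=\frac12\min_{|\xi|\leq1/4}\bar\varphi(\xi)$.

\medskip
{\bf Step 3}: we prove the strong form of (\ref{R1}). Fix an integer $j\geq1/\beta$ so large that subsets of the unit sphere of diameter $20\theta^{j-1}$ have normalized area at most $\theta$. Put $\delta=\theta^{2j}$ and $r_0=\lceil\delta L\rceil$. Fix a finite smooth partition of unity $(\varphi_i)$ on the sphere, with $\varphi_i$ supported within distance $\delta$ of a unit vector $\nu_i$. Let $z_i$ be a grid point nearest to $L\nu_i/2$.

Call $i$ {\it fine} if $(z_i,r_0\theta^{-k})$ is $\beta$-regular for $1\leq k\leq j$. Each index fails to be fine with probability at most $CL^{-K}$. By Lemma \ref{lm:loc}(b), outside an event of probability $CL^{-2K}$, any two indices that are not fine satisfy $|z_i-z_{i'}|\leq7\theta^{j-1}L$. The union of the supports of the corresponding $\varphi_i$ then has area at most $\theta$. Assume that this is the case.

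Let $u$ be harmonic in $B(0,L)$, with values in $[0,1]$ on $\CC\cap B(0,L+1)$. Let $u_i^+$ and $u_i^-$ be its maximum and minimum on $\CC\cap B(z_i,r_0+1)$, both $0$ if this set is empty. Put $\varphi^\pm=\sum_iu_i^\pm\varphi_i$. For fine $i$ we have $u_i^+-u_i^-\leq\theta^{j\beta}\leq\theta$, so the mean of $\varphi^+-\varphi^-$ on the sphere is at most $2\theta$. Moreover $u(Y_\nn)$ lies between the values of $\varphi^-$ and $\varphi^+$ at $Y_\nn/|Y_\nn|$. Since $u(x)=E^\o_x[u(Y_\nn)]$, (\ref{eq:exit}) gives, for $x,x'\in\CC\cap B(0,\theta L+1)$,
\[
u(x)-u(x')\leq\bar\varphi^+(2x/L)-\bar\varphi^-(2x'/L)+C\lambda^{-1/20}\leq C(d)\,\theta\,.
\]
Here we used the interior gradient bound for harmonic functions with values in $[0,1]$. For small $\theta$, the right-hand side is at most $\theta^{9/10}/2$. \qed

\begin{prop}\label{prop:reg}
If $\kappa$ is small, then, for all large integers $r$, (\ref{eq:I}) holds and
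\begin{equation}\label{eq:pass}
Q[(0,r)\hbox{ is passable and satisfies (\ref{R2})}]\geq1-\exp(-r^c)\,.
\end{equation}
\end{prop}

{\it Proof}: by Lemmas \ref{lm:rev}(b) and \ref{lm:conc}(b), Lemma \ref{lm:reg} applies to $Q_*$ with $\gamma=\beta/4$. So, for large $r$, $(0,r)$ is strongly regular with $Q_*$ probability at least $1-r^{-K}/4$. Apply Lemma \ref{lm:loc}(b) to the event that $(0,r)$ is strongly regular when all weights are replaced by $1$, and use Remark \ref{rk:cont}. We find $r_1$ such that, for each fixed $r\geq r_1$, (\ref{eq:I}) holds when $\kappa$ is small enough.

By Lemma \ref{lm:conc}(a) and Lemma \ref{lm:reg} with $\gamma=\frac1{12}$, there is $L_1\geq r_1^{2/\eta}$ with the following property: if $L\geq L_1$ and (\ref{eq:I}) holds for all integers $r\in[L^{\eta/2},L/2]$, then (\ref{eq:I}) and (\ref{eq:pass}) hold for $r=L$. Choose $\kappa$ so that (\ref{eq:I}) holds for $r_1\leq r\leq L_1$, and conclude by induction. \qed

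\subsection{Traps}\label{ss:trap}

\begin{prop}\label{prop:trap}
If $\kappa$ is small, then (\ref{eq:G}) holds.
\end{prop}

\begin{rmk}\label{rk:trap}
If $q>0$ and $p+2q<1$, the tail of $G(0)$ is no better than polynomial. Consider a dead-end corridor of length $n$ whose closed end is the origin, and from each inner point of which a one-way edge leads to a parallel one-way lane running back to the origin. This pattern has probability at least $e^{-C(p,q)n}$ and forces $G(0)\geq ce^{cn}$. The proof must therefore keep the cost of crossing a defective region linear in its size.
\end{rmk}

{\it Proof of Proposition \ref{prop:trap}}: let $t$ be large. Let $s$ be an integer of the order of a sufficiently large power of $\log t$. By (\ref{eq:pass}), outside an event of probability $Ct^{-K}$, (\ref{R2}) holds at $(0,s\theta^{-j})$ for all $j\geq0$. We assume this, and that $0\in\CC$. By Lemma \ref{lm:hit}, the walk started outside $B(0,s)$ hits $0$ with probability at most $\frac12$. Hence $G(0)<\infty$, and the function
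\[
w(y)=1+G(0)\,P^\o_y[X\hbox{ never visits }0]\,,\qquad y\in\CC\,,
\]
satisfies $w\geq1=w(0)$, $\LL^\o w=\1_{\{0\}}$, and $w\geq G(0)/2$ outside $B(0,s)$. Nonzero jump rates are at least $1/(4d)$, so
\begin{equation}\label{eq:edge}
w(y')\leq8d\,w(y)\qquad\hbox{if }y,y'\in\CC\hbox{ and }a(y,y')=1\,.
\end{equation}
We shall bound $w$ along a route that leads out of $B(0,s)$.

We use the cells of Section \ref{ss:geo} with a new large $N$, and then take $\kappa\leq N^{-3d}$ small in terms of $N$. Until $N$ is fixed at the end of the proof, constants do not depend on it. Let $E_i$ be the event that the inequality of Lemma \ref{lm:rev}(a) holds with $z=Ni$ and $r=3dN$ when all weights are replaced by $1$. Call the site $i$ {\it bad} if it is not good, or if $E_i^\circ$ fails, or if $0\in B(Ni,3dAN)$. Badness has a bounded range of dependence. By (\ref{eq:good}), Lemma \ref{lm:rev} and Remark \ref{rk:cont}, all but $C$ sites are bad with probability at most $C\exp(-N^c)$. So bad $*$-clusters are finite. Again by Remark \ref{rk:cont}, if $i$ is not bad then
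\begin{equation}\label{eq:harn}
\max w\leq2C_H\min w\qquad\hbox{on }\CC\cap B(Ni,3dN)\,.
\end{equation}
Put $\xi_i=\1_{\{i\text{ is bad}\}}+N^d\,\1_{\{\text{a one-way edge meets }\Lambda_i\}}$ and $\xi(D)=\sum_{i\in D}\xi_i$.

\medskip
{\bf Step 1}: we cross a bad $*$-cluster $D$. Let $y\in\CC$ lie in a cell of $D\cup\partial D$. We claim that every cell of $\partial_\infty D$ meets $\CC$, and that every point $y'\in\CC$ of such a cell satisfies
\begin{equation}\label{eq:cross}
\log w(y')\leq\log w(y)+C\,\xi(D)\log N\,.
\end{equation}
An infinite self-avoiding directed path from $y$ stays in $\CC$ and visits a cell of $\partial_\infty D$. Let $\pi$ be such a path, stopped at the first such visit. By Section \ref{ss:geo}, if one cell of a part of $\partial D$ meets $\CC$, then all cells of this part do. This gives the first assertion.

Let $V$ be the set of points of $\CC$ in the cells of $D$, and $V'$ the set of those in the cells of $\partial D$. The {\it level} of $x\in\CC$ is $\lfloor\log w(x)/(3d\log N)\rfloor$. Call a level {\it marked} if it contains the origin, a point of $V'$, an endpoint of a one-way edge meeting $V$, or more than $N^d$ points of $V$. By (\ref{eq:harn}), each cell of $\partial D$ marks at most two levels. So at most $C\xi(D)$ levels are marked. It suffices to show that every level $k$ above that of $y$ and below that of $y'$ is marked.

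Suppose that $k$ is not. By (\ref{eq:harn}) and $*$-connectedness, the points of $\CC$ in the cells of one part of $\partial D$ are all below level $k$ or all above it. Therefore $\pi$ ends above level $k$. Also, each of its sojourns in a finite component of $D^c$ begins and ends on the same side of level $k$. Hence some piece of $\pi$ contained in $V\cup V'$ goes from below level $k$ to above it.

Put $b_0=N^{3dk}$ and $b_1=N^{3d}b_0$. Let $S$ be the set of points of $V$ of level $k$, so that $\#S\leq N^d$. Consider the above piece of $\pi$ between its last visit to $\{w\leq b_1/2\}$ before it first reaches $\{w\geq b_1\}$, and the latter time. By (\ref{eq:edge}), all these steps start in $S$. So one of them, from $x$ to $x'$ say, satisfies $w(x')-w(x)\geq b_1/(2N^d)$.

At a point $z\in S$, the function $w$ is harmonic and every edge is two-way or closed. With (\ref{eq:edge}), this yields
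\[
\sum_{z';\ a(z,z')=1}(w(z')-w(z))\leq C\kappa\,b_1\,.
\]
Sum over $S_x=\{z\in S;\,w(z)\leq w(x)\}$. The edges inside $S_x$ cancel. Any other edge leads to a point $z'\in V\cup V'$ with $w(z')>w(x)$ or $w(z')<b_0$. Edges of the first kind contribute positively, and $(x,x')$ is one of them. For an edge of the second kind, (\ref{eq:edge}) applied from $z'$ to $z$ gives $w(z)\leq8d\,b_0$. We conclude that
\[
\frac{b_1}{2N^d}\leq CN^d\,(b_0+\kappa b_1)\leq CN^{-2d}\,b_1\,,
\]
which is false for large $N$. This proves (\ref{eq:cross}).

\medskip
{\bf Step 2}: we construct the route. For $k\geq0$, let $r_k=2^kN$, and let $z_k(y)$ be a point of the grid $\lfloor r_k/(10d)\rfloor\Z^d$ nearest to $y$. For $z$ in this grid, put $\chi(k,z)=1$ if $0\in B(z,r_k)$ or if the event $\{(z,r_k)\hbox{ is passable}\}^\circ$ fails. Put $\chi(k,z)=0$ otherwise. Given $y\in\CC$, let $k(y)$ be the least $k$ with $\chi(k,z_k(y))=1$. We define a successor $y'\in\CC$ of $y$, and a set of sites $D(y)$, as follows.
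\begin{itemize}
\item If $k=k(y)\geq1$, then $w$ is harmonic in the passable ball $B(z_{k-1}(y),r_{k-1})$. By optional stopping, this ball contains a point $y'$ with $y'_1\geq y_1+r_{k-1}/8$ and $w(y')\leq w(y)/c_0$. We set $D(y)=\emptyset$.
\item If $k(y)=0$, let $\Lambda_i$ be the cell of $y$. If neither $i$ nor $i+e_1$ is bad, we take $y'\in\CC\cap\Lambda_{i+e_1}$ and $D(y)=\emptyset$; then (\ref{eq:harn}) applies. Otherwise $D(y)$ is the bad $*$-cluster containing $i$ or $i+e_1$. We choose $i'\in D(y)$ with maximal first coordinate and take $y'\in\CC\cap\Lambda_{i'+e_1}$; then (\ref{eq:cross}) applies.
\end{itemize}
Start from $y^0=0$, and iterate until the first index $n$ with $|y^n|\geq s$. The {\it record} of the route is the sequence $\dd=(k_j,z^j,D_j)_{j<n}$, where $k_j=k(y^j)$, $z^j=z_{k_j}(y^j)$ and $D_j=D(y^j)$.

The first coordinate increases along the route. A step with $k_j\geq1$ increases it by at least $r_{k_j}/16$. A step with $k_j=0$ leads to a cell strictly to the right of the current cell and of all cells of $D_j$. Therefore the sets $D_j$ are disjoint, and each pair $(k,z)$ occurs at most $C$ times. Also $k_j\leq C\log s$, since $|y^j|<s$. For any sequence $\dd$ that can arise as a record, define
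\[
|\dd|=\sum_j(1+k_j+\#D_j)\,,\qquad\Sigma(\dd)=\sum_j\big((1+k_j)\,\chi(k_j,z^j)+\xi(D_j)\big)\,.
\]
The actual record satisfies
\begin{equation}\label{eq:rec}
\Sigma(\dd)\geq|\dd|\qquad\hbox{and}\qquad\log(G(0)/2)\leq\log w(y^n)\leq C_2\,\Sigma(\dd)\log N\,.
\end{equation}

\medskip
{\bf Step 3}: we sum over records. Given $z^j$, there are at most $C^b$ choices for a set $D_j$ with $b$ elements. Given $(k_j,z^j,D_j)$ and $k_{j+1}$, there are at most $C(2^{k_j}(1+\#D_j))^d$ choices for $z^{j+1}$. So there are at most $C^b$ records with $|\dd|=b$.

Put $\mu=2C_2(K+1)\log N$. We claim that, for each fixed record,
\begin{equation}\label{eq:mgf}
Q[\exp(\mu\Sigma(\dd))]\leq2^{|\dd|}\exp(C\mu\log^2s)\,.
\end{equation}
The indicators that equal $1$ because of their proximity to the origin contribute at most $C\log^2s$ to $\Sigma(\dd)$. The remaining variables split into families of independent variables: $C$ families for the $\xi_i$ and, for each $k$, $C$ families for the $\chi(k,\cdot)$. Apply H\"older's inequality, with a large constant exponent for the former and exponent $C(1+k)^2$ for the latter. By (\ref{eq:pass}), the expectations that appear are bounded by
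\[
1+Ce^{C\mu-N^c}+C\kappa N^de^{C\mu N^d}\qquad\hbox{or}\qquad1+C\exp\big(C\mu(1+k)^3-(2^kN)^c\big)\,.
\]
They are all at most $2$ if $N$ is large and then $\kappa$ is small. There are at most $|\dd|$ of them, and (\ref{eq:mgf}) follows.

By (\ref{eq:rec}), if $G(0)>t$, then some record satisfies $\mu\Sigma(\dd)\geq\frac\mu2|\dd|+(K+1)\log(t/2)$. By (\ref{eq:mgf}), this has probability at most
\[
(t/2)^{-K-1}\exp(C\mu\log^2s)\sum_{b\geq1}\big(Ce^{-\mu/2}\big)^b\,.
\]
We fix $N$ so large that, in addition to the previous requirements, the series converges. Since $\log s\leq C\log\log t$, we obtain (\ref{eq:G}). \qed

\subsection{Convergence of the process}

By Propositions \ref{prop:reg} and \ref{prop:trap}, parts (a) and (c) of Lemma \ref{lm:conc} hold at all large scales. Let $\mathcal{G}_\ell$ be the event that every $x\in\CC\cap B(0,\ell^2)$ is $(\ell,\frac1{12})$-balanced and satisfies $|t_\ell(x)-m_\ell|\leq\ell^{-1/12}$. Then $Q[\mathcal{G}_\ell^c]\leq C\ell^{-d}$. So $Q$ almost surely $\mathcal{G}_\ell$ holds for all but finitely many $\ell$.

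Start the walk at $0\in\CC$. Let $T_0=0$ and $Y_n=X(T_n)$, where $T_{n+1}$ is the first time after $T_n$ at which the walk leaves $B(Y_n,R_n)$. Here the $R_n$ are independent and uniform in $[\ell,2\ell]$. Put $\Delta_n=Y_{n+1}-Y_n$, and let $E_n$ denote conditional expectation given the past up to $T_n$. On $\mathcal{G}_\ell$, as long as $|Y_n|<\ell^2$,
\begin{equation}\label{eq:mom}
\begin{gathered}
E_n[\Delta_n]=O(\ell^{11/12})\,,\qquad E_n[\Delta_n\otimes\Delta_n]=\ell^2\Big(\frac7{3d}Id+O(\ell^{-1/12})\Big)\,,\\
E_n[T_{n+1}-T_n]=\ell^2\big(m_\ell+O(\ell^{-1/12})\big)\,.
\end{gathered}
\end{equation}

\medskip
{\bf Convergence of the clock}: let $\ell^{1.01}\leq L\leq\ell^{1.04}$, and let $\nn(R)$ be the first $n$ with $|Y_n|\geq R$. While $|Y_n|\leq2L$, (\ref{eq:mom}) shows that the mean increment of $|Y_n|^2$ is $\frac73\ell^2(1+O(\ell^{-1/100}))$. By optional stopping, for $L/2\leq R\leq2L$,
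\[
E^\o_0[T_{\nn(R)}]=\ell^2\big(m_\ell+O(\ell^{-1/12})\big)E^\o_0[\nn(R)]=\frac37R^2\big(m_\ell+O((1+m_\ell)\ell^{-1/100})\big)\,.
\]
Now $T_{\nn(R-3\ell)}\leq\tau(0,R)\leq T_{\nn(R)}$. Averaging over $R\in[L,2L]$ gives $t_L(0)=m_\ell+O((1+m_\ell)\ell^{-1/100})$. For large $\ell$ the event $\{0\in\CC\}\cap\mathcal{G}_\ell\cap\mathcal{G}_L$ has positive probability, and hence
\[
|m_L-m_\ell|\leq C(1+m_\ell)\,\ell^{-1/100}\,.
\]
Apply this along a sequence $\ell_{k+1}=\lceil\ell_k^{1.02}\rceil$. The errors are summable, and the intervals $[\ell_k^{1.01},\ell_k^{1.04}]$ cover all large integers. So $m_L$ has a finite limit $m(Q)$, and
\begin{equation}\label{eq:rate}
|m(Q)-m_\ell|\leq C(1+m_\ell)\,\ell^{-1/100}\,.
\end{equation}

Almost surely on $\{0\in\CC\}$ we have $t_L(0)\to m(Q)$. Under $Q_*$, the rescaled walk converges to a Brownian motion by \cite{MP,BB}, so that $\liminf t_L(0)>0$. Thus $m(Q_*)>0$. For fixed $\ell$, the number $m_\ell$ is the mean of the bounded variable $F$ from Step 4 of the proof of Lemma \ref{lm:conc}. By Lemma \ref{lm:loc}(a) and Remark \ref{rk:cont}, it tends to its value under $Q_*$ as $\kappa\to0$. Since (\ref{eq:rate}) is uniform in $Q$, we get $m(Q)\to m(Q_*)$. In particular $m(Q)>0$ for small $\kappa$.

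\medskip
{\bf The invariance principle}: fix $\o$ such that $0\in\CC$ and $\mathcal{G}_\ell$ holds for all but finitely many $\ell$. Given $\eps$, take $\ell=\lfloor\eps^{-30/31}\rfloor$ and $\lambda=1/(\eps\ell)$, so that $\lambda\sim\ell^{1/30}$. During $O(\lambda^2)$ steps the chain stays in $B(0,\ell^2)$, and (\ref{eq:mom}) applies.

The increments $\eps\Delta_n$ are bounded by $3/\lambda$. Their conditional mean is $o(\lambda^{-2})$, and their conditional covariance is $\lambda^{-2}(\frac7{3d}Id+o(1))$. By the martingale invariance principle, see \cite[Chapter 7]{EK}, the process $\eps Y_{\lfloor\lambda^2t\rfloor}$ converges in law to a Brownian motion with covariance $\frac7{3d}Id$.

For $x\in B(0,\ell^2)$ and $y\in\CC\cap B(x,2\ell)$, we have $E^\o_y[\tau(x,2\ell)]\leq(4\ell)^2t_{4\ell}(y)=O(\ell^2)$. By the Markov property, it follows that $E_n[(T_{n+1}-T_n)^2]=O(\ell^4)$. With (\ref{eq:mom}) and Doob's inequality, this shows that $\eps^2T_{\lfloor\lambda^2t\rfloor}\to m(Q)\,t$ in probability, locally uniformly in $t$.

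Finally, $|\eps X(t)-\eps Y_n|\leq3/\lambda$ for $T_n\leq t\leq T_{n+1}$. Since $0<m(Q)<\infty$, inverting the time change proves Theorem \ref{theo}, with
\[
\sigma^2(Q)=\frac7{3d\,m(Q)}\,.
\]
\qed

\end{document}
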